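\documentclass[a4paper,11pt]{article}
\usepackage{amsmath,amssymb,amsthm,indentfirst}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{Lemma}{Lemma}[section]
\newtheorem{remark}{Remark}[section]
\newcommand{\R}{\mathbb{R}}
\newcommand{\e}{\varepsilon}
\newcommand{\cK}{\mathcal K}
\newcommand{\cR}{\mathcal R}
\newcommand{\cT}{\mathcal T}
\newcommand{\cE}{\mathcal E}
\newcommand{\cG}{\mathcal G}

\title{Universal Blow-up Profile and Asymptotic Lifespan of Small Solutions to the Quadratic Wave Equation Outside of an Obstacle in Four Space Dimensions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We describe the blow-up of small solutions to $\Box u=u^2$ in four space dimensions, in the whole space and outside of a nontrapping obstacle. For all nonzero smooth compactly supported data of size $\e\to0$, the solution, rescaled by its lifespan, converges to one and the same radial solution, up to a Lorentz transformation and a dilation. We also determine the lifespan up to a factor $1+o(1)$: it is asymptotic to $C_0\e^{-4}\exp(\tau_0\e^{-2}+\tau_1\e^{-1})$. No sign or symmetry condition is imposed. The proof reduces the wave equation to a conformally invariant flow on $S^3$, whose positive solutions approach the solutions of a fractional Yamabe equation.
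\end{abstract}

\noindent{\bf 2020 MR Subject Classification} 35L71; 35L20; 35B44; 35B40.

\section{Introduction and Main Result}

We are concerned with the way in which small solutions of
\begin{equation}\label{P}
\begin{cases}
\Box u=u^2,\quad t>0,\ x\in\Omega=\R^4\setminus\cK,\\
u|_{\partial\cK}=0,\\
t=0:\ u=\e f,\ u_t=\e g
\end{cases}
\end{equation}
break down. Here $\Box=\partial_t^2-\Delta$, and $f,g\in C_c^\infty(\Omega)$ are real and not both zero. The obstacle $\cK$ is either empty, or compact, smooth and nontrapping with connected complement. Strictly star-shaped obstacles are examples. The lifespan is
\[
T_\e=\sup\{T>0:\ \eqref{P}\text{ has a classical solution on }[0,T]\}.
\]

Let us first recall what is known for the Cauchy problem. For general quadratic quasilinear equations in four space dimensions, H\"ormander \cite{Ho} obtained $\log T_\e\ge c\e^{-1}$, and global existence when the term $u^2$ is absent. Li and Zhou \cite{LZ} improved the bound to $c\e^{-2}$; see also Lindblad and Sogge \cite{LS}. Thus it is the term $u^2$ which limits the lifespan, and its power is the critical Strauss exponent. Under sign conditions on the data, Yordanov and Zhang \cite{YZ} and Zhou \cite{Zh} proved blow-up, and Takamura and Wakasa \cite{TW} proved $\log T_\e\le C\e^{-2}$; see also \cite{ZH,ISW}.

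For the obstacle problem, the bound $\log T_\e\ge c\e^{-1}$ is due to Du, Metcalfe, Sogge and Zhou \cite{DMSZ}. Zha and Zhou \cite{ZZ}, whose paper is our starting point, proved $\log T_\e\ge c\e^{-2}$ for quasilinear equations outside of a star-shaped obstacle and left its sharpness open. Wang \cite{Wa} proved the same bound for \eqref{P} with nontrapping obstacles. Sobajima and Wakasa \cite{SW} obtained $\log T_\e\le C\e^{-2}$ when $\cK$ is a ball and a weighted mean of $g$ is positive.

These works give the order of $\log T_\e$, but not the shape of the solution at times comparable to $T_\e$. The closest result of that kind known to us is Lindblad's \cite{Li}. It concerns $\Box u=u^2$ in three space dimensions, a subcritical case, where the rescaled limiting problem retains a function determined by the data. We show that in the critical case the solution forgets both the data and the obstacle. Only a length scale and a Lorentz frame remain.

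The reason is as follows. Let $A(s,\omega)$ measure the $L^2$ mass radiated in the direction $\omega$ up to the retarded time $e^s$. We rewrite the wave equation as a Volterra equation in $s$ and find that, to leading order,
\begin{equation}\label{flow}
A'=(KA)^2,\qquad KA(\omega)=\frac1{2\pi^2}\int_{S^3}\frac{A(\omega')}{|\omega-\omega'|^2}\,d\omega'.
\end{equation}
This equation is conformally invariant, and each of its nonnegative solutions becomes constant in a suitable conformal frame as it blows up. The amplitude of $A$ has to grow from $\e^2$ to order one, so this relaxation is complete before the wave leaves the perturbative regime. The cubic correction to \eqref{flow} produces the factor $\e^{-4}$ in the lifespan.

Several of our tools come from earlier work. The slow evolution in $\log t$ is analogous to the renormalization group treatment of marginal terms in \cite{BKL}. Deriving a Harnack inequality for a conformal flow from reflections is an idea of Ye \cite{Ye}, used for the fractional Yamabe flow in \cite{JX}. We also use the classification theorem of \cite{CLO,YL}, the test function method of \cite{ZH,ISW}, Levine's concavity argument \cite{Le}, and a cutoff near the obstacle as in \cite{ZZ}.

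After a translation and a scaling, we may suppose that a nonempty $\cK$ lies in $\{|x|<1/2\}$ and has $0$ as an interior point. We extend $u$ by zero to $\cK$, and write
\[
u_\lambda(t,x)=\lambda^2u(\lambda t,\lambda x),\qquad \rho=\sqrt{t^2-|x|^2}.
\]
The letter $\Lambda$ denotes a proper orthochronous Lorentz transformation. Our main results are the following.

\begin{theorem}\label{T1}
There exist numbers $T_*(\Lambda)\in(0,\infty)$ and a radial solution $U\in L^2_{loc}(\mathcal D)$ of $\Box U=U^2$ on $\mathcal D=\bigcup_\Lambda\Lambda(\{t<T_*(\Lambda)\})$, independent of $\cK,f,g$, with the following properties.

{\rm(i)} $U=0$ for $t<|x|$, and
\begin{equation}\label{vertex}
\lim_{\lambda\to0}|\log\lambda|\,U_\lambda(t,x)=\frac2{\rho(t+\rho)},\qquad 0<|x|<t.
\end{equation}
Moreover $U\in L^4_{loc}(\mathcal D\cap\{t>|x|\})$ and $U\circ\Lambda\in C((-\infty,T_*(\Lambda));L^2)$. The solution $U\circ\Lambda$ blows up at time $T_*(\Lambda)$: for small $c>0$ it is not in $L^4(\{|x|+c<t<T_*(\Lambda)\})$.

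{\rm(ii)} For any $\cK,f,g$ as above, $T_\e<\infty$ for small $\e$, and there is a $\Lambda$ such that the solution $u$ of \eqref{P} satisfies, with $\lambda_\e=T_\e/T_*(\Lambda)$,
\begin{equation}\label{conv}
\lim_{\e\to0}\ \sup_{0\le t\le T}\|u_{\lambda_\e}(t)-U\circ\Lambda(t)\|_{L^2(\R^4)}=0
\quad\text{for every }T<T_*(\Lambda).
\end{equation}
\end{theorem}

\begin{theorem}\label{T2}
For any $\cK,f,g$ as above, there are constants $C_0>0$, $\tau_0>0$ and $\tau_1\in\R$ such that
\begin{equation}\label{life}
T_\e=(C_0+o(1))\,\e^{-4}\exp\Big(\frac{\tau_0}{\e^2}+\frac{\tau_1}{\e}\Big),\qquad\e\to0.
\end{equation}
\end{theorem}

\begin{remark}
Let $\mathcal F(q,\omega)=\lim_{r\to\infty}r^{3/2}u_{\rm lin}(q+r,r\omega)$ be the radiation field of the linear solution with data $(f,g)$. The proof shows that $\tau_0$ is the blow-up time of \eqref{flow} with initial value $A_0=\frac12\int\mathcal F^2dq$, and that $\Lambda$ is given by the blow-up profile of this solution. If $\cK,f,g$ are merely invariant under $x\mapsto-x$, then one can take $\Lambda=I$, and the limit is radial.
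\end{remark}

\begin{remark}
The $L^2$ norm in \eqref{conv} is scale invariant. The solution $U$ has zero Cauchy data, so uniqueness fails in $C_tL^2_x$. We do not treat quasilinear equations, nor the local structure of the singularities of $U$.
\end{remark}

The paper is arranged as follows. Section 2 fixes the notation. Sections 3 and 4 contain the estimates in Minkowski space-time and outside of the obstacle. Equation \eqref{flow} is studied in Section 5 and the Volterra equation in Section 6. Both theorems are proved in Section 7.

\section{Some Notations}

Write $x=r\omega$ and $\partial=(\partial_t,\nabla)$. Let $P=(1-\Delta_{S^3})^{1/2}$, which equals $\ell+1$ on spherical harmonics of degree $\ell$. Then $K=P^{-1}$. Let $H$ be the real algebra $H^2(S^3)\subset C(S^3)$, with $|A|_H=\|P^2A\|_{L^2}$. Functions of $(t,x)$ are regarded as $H$-valued functions of $(t,r)$.

In the forward light cone put
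\[
q=t-r,\qquad s=\log q,\qquad y=\frac q{2r},\qquad\text{so that}\quad 1+y=\frac{t+r}{2r}.
\]
The \emph{profile} $W=W[u]$ of a solution $u$, and the profile $N$ of a source $F$, are defined by
\begin{equation}\label{prof}
u=\sqrt2\,q^{-1/2}r^{-3/2}W(s,y),\qquad F=2q^{-1}r^{-3}N(s,y).
\end{equation}
Thus $F=u^2$ means $N=W^2$, the value $y=0$ is null infinity, and $W[u_\lambda](s,y)=W[u](s+\log\lambda,y)$. If $u$ is supported in the cone, then
\begin{equation}\label{L2}
\|u(t)\|_{L^2}^2=2\int_{-\infty}^{\log t}\Big\|W\Big(s,\frac{e^s}{2(t-e^s)}\Big)\Big\|^2_{L^2(S^3)}ds.
\end{equation}

Let $X$ be the algebra of functions $W:[0,\infty)\to H$ with finite norm
\[
\|W\|=\sup_y(1+y)^{3/4}|W(y)|_H+\sup_{y\ne\tilde y}\frac{|W(y)-W(\tilde y)|_H}{|y-\tilde y|^{1/4}}.
\]
All profiles are continuous in $(s,y)$ with values in $H$, and integrals in $s$ are taken pointwise in $y$.

We denote by $\Box^{-1}$ and $\cG$ the forward solution operators in $\R^4$ and in $\Omega$, the latter with the Dirichlet condition. Fix a smooth $\chi:\R\to[0,1]$ with $\chi=1$ on $(-\infty,0]$ and $\chi=0$ on $[1,\infty)$. Put $\chi_S=\chi(s-S)$ and $\chi_\infty=1$. If $\cK\neq\emptyset$, let $\beta$ be a smooth radial function equal to $0$ for $r\le1$ and to $1$ for $r\ge2$. If $\cK=\emptyset$, let $\beta=1$.

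\section{Some Estimates in Minkowski Space-time $\R^{1+4}$}

\subsection{Representation Formula}
For $z>0$ define an operator on $H$ by
\[
\cR(z)=\frac1\pi\int_0^\pi\Big(z-\sin^2\frac\varphi2\Big)_+^{-1/2}\cos(\varphi P)\,d\varphi
\]
(compare \cite{CT}). Since $\|\cos(\varphi P)\|\le1$ and $\int_0^\pi\cos(\varphi P)d\varphi=0$,
\begin{equation}\label{Rb}
\|\cR(z)\|\le C\big(1+\big|\log|1-z|\big|\big)\quad(z\le2),\qquad\|\cR(z)\|\le Cz^{-3/2}\quad(z\ge2).
\end{equation}
In particular $(z^{-3/4}+z^{1/4})\|\cR(z)\|$ is integrable. Put
\[
k(\kappa,z)=\big((1+\kappa)(\kappa+z)\big)^{-1/2}.
\]

\begin{Lemma}\label{rep}
Suppose that $F=0$ for $q\le1$ and that $(1+y)|N|_H$ is bounded for bounded $s$. Then $u=\Box^{-1}F$ is given, in the variables $(q,r)$, by
\begin{equation}\label{rep1}
r^{3/2}u=\int_0^q\frac{dq'}{\sqrt{2d}}\int_0^\infty k(\kappa,z)\cR(z)\,r'^3F(q',r')\,dz,
\end{equation}
where $d=q-q'$, $\kappa=\frac d{2r}$ and $r'=\frac{d(1+\kappa)}{2(\kappa+z)}$. Equivalently,
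\[
W(s)=(\cT*N)(s):=\int_0^\infty\cT(\sigma)N(s-\sigma)\,d\sigma,
\]
where, with $\lambda=e^{-\sigma}$, $\kappa=(1-\lambda)y$ and $y'=\frac\lambda{1-\lambda}\frac{\kappa+z}{1+\kappa}$,
\begin{equation}\label{Tdef}
[\cT(\sigma)N](y)=\frac1{\sqrt{1-\lambda}}\int_0^\infty k(\kappa,z)\cR(z)N(y')\,dz.
\end{equation}
Only values of $F$ at earlier times enter these formulas.
\end{Lemma}
\begin{proof}
By approximation we may take $F$ smooth. Let $u^{(\ell)},F^{(\ell)}$ be the coefficients of a spherical harmonic of degree $\ell$. In plane polar coordinates, $ru^{(\ell)}e^{i(\ell+1)\varphi}$ is a smooth solution of the two-dimensional wave equation with source $rF^{(\ell)}e^{i(\ell+1)\varphi}$. Poisson's formula gives
\[
r^{3/2}u=\frac12\iint_{t-t'>|r-r'|}\cR(z)\,r'^{3/2}F\,dr'dt',\qquad z=\frac{(t-t')^2-(r-r')^2}{4rr'}.
\]
At fixed $q'$ we have $z=\frac{d(1+\kappa)}{2r'}-\kappa$ and $r'^{-3/2}|dr'|=\sqrt{2/d}\;k\,dz$. This proves \eqref{rep1}. Substituting \eqref{prof} and $q'=\lambda q$ gives \eqref{Tdef}.
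\end{proof}

\subsection{Long Memory and Short Memory}
For $A\in H$ put $\cE A(y)=\int_0^\infty k(y,z)\cR(z)A\,dz$. Define $\zeta\in(0,1]$ by $y=(1-\zeta)^2/(4\zeta)$. With $b=\sin^2(\varphi/2)$, we have as $M\to\infty$
\[
\int_b^M\frac{dz}{\sqrt{(z-b)(z+y)}}=\log\frac{4M}{b+y}+o(1)
=\log(16M\zeta)+2\sum_{\nu\ge1}\frac{\zeta^\nu}\nu\cos\nu\varphi+o(1).
\]
Therefore
\begin{equation}\label{E}
\int_0^\infty\frac{\cR(z)\,dz}{\sqrt{y+z}}=\zeta^PK,\qquad
\cE A(y)=\frac{\zeta^PKA}{\sqrt{1+y}},\qquad\cE A(0)=KA.
\end{equation}
Since $\zeta=r/(t+\rho)$, the function with profile $\cE1$ is $2/(\rho(t+\rho))$.

\begin{Lemma}\label{split}
We have
\begin{equation}\label{wt}
(1+y)\,|[\cT(\sigma)N](y)|_H\le C(1+\sigma^{-1/2})\sup_{z>0}\,(1+y')|N(y')|_H.
\end{equation}
Moreover $\cE:H\to X$ is bounded, and $\cT(\sigma)N=\cE[N(0)]+D(\sigma)N$ with
\begin{equation}\label{D}
\|D(\sigma)\|_{X\to X}\le C(1+\sigma^{-1/2})e^{-\sigma/4}.
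\end{equation}
\end{Lemma}
\begin{proof}
Both $k$ and $\kappa\partial_\kappa k$ are bounded by $C(1+\kappa)^{-1}(1+z^{-1/2})$, and a $\kappa$-derivative costs a factor $1+1/z$. Hence their $C^{1/4}$ seminorms in $\kappa$ are at most $C(1+z^{-3/4})$. By \eqref{Rb}, both $\cE$ and $y\partial_y\cE$ are bounded from $H$ to $X$. Next,
\[
1+y'\ge\frac{1+y}{1+\kappa},\qquad|\partial_yy'|=\frac{\lambda|1-z|}{(1+\kappa)^2}\le\lambda(1+z).
\]
The first inequality gives \eqref{wt} and its analogue with the weight $(1+y)^{3/4}$. Together with the second one it gives $\|\cT(\sigma)\|_{X\to X}\le C(1-\lambda)^{-1/2}$. This proves \eqref{D} for $\lambda\ge1/2$.

Let $\lambda\le1/2$. Then $y'\le2\lambda(1+z)$ and $1+\kappa\ge(1+y)/2$. The function $y\mapsto N(y')-N(0)$ and its $C^{1/4}$ seminorm are bounded by $C\lambda^{1/4}(1+z)^{1/4}\|N\|$. So its contribution to \eqref{Tdef} has norm at most $C\lambda^{1/4}\|N\|$. The contribution of $N(0)$ is $(1-\lambda)^{-1/2}\cE[N(0)]((1-\lambda)y)$. By the bound on $y\partial_y\cE$, this differs from $\cE[N(0)]$ by at most $C\lambda\|N\|$.
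\end{proof}

\begin{Lemma}\label{const}
Let $\bar D=\int_0^\infty D(\sigma)d\sigma$. Then $[\bar D(\cE1)^2](0)=-1$.
\end{Lemma}
\begin{proof}
Here $N=(\cE1)^2=4\zeta^3/(1+\zeta)^2$. Put $y=0$ in \eqref{Tdef} and write $N=1+(N-1)$. In the second part replace the variable $\lambda$ by $y'=\lambda z/(1-\lambda)$, so that $\frac{d\lambda}{\lambda\sqrt{(1-\lambda)z}}=\frac{dy'}{y'\sqrt{y'+z}}$. By \eqref{E},
\begin{align*}
[\bar DN](0)&=\int_0^1\Big(\frac1{\sqrt{1-\lambda}}-1\Big)\frac{d\lambda}\lambda+\int_0^\infty\zeta\,(N(y)-1)\frac{dy}y\\
&=\log4-\int_0^1\frac{4\zeta^2+3\zeta+1}{1+\zeta}\,d\zeta=-1.\qedhere
\end{align*}
\end{proof}

\subsection{Localized Sources}
\begin{Lemma}\label{loc}
Let $h$ be Lipschitz in $(t,r)$ and supported in $\{r\le r_0,\ q\ge1\}$, with $|h|_H+|\partial_th|_H+|\partial_rh|_H\le t^{-11/8}$. Then $\|W[\Box^{-1}h](s)\|\le Ce^{-s/8}$.
\end{Lemma}
\begin{proof}
We use \eqref{rep1}, where now $r'\le r_0$. If $d\ge4r_0$, this forces $z\ge d/(2r_0)\ge2$, whatever the value of $\kappa$. We have $kr'^3\le Cz^{-1/2}$. Since $k=\sqrt{2r'/d}\,(1+\kappa)^{-1}$ and $r'\le r(1+\kappa)$, we also have $kr'^3\le Crd^{-1/2}$. Hence $kr'^3\le Cr^{3/4}d^{-3/8}z^{-1/8}$. Using the first bound for $r\ge1$ and the last for $r\le1$, we get from \eqref{Rb}
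\begin{align*}
|r^{3/2}\Box^{-1}h|_H&\le C\min(1,r)^{3/4}\int_1^q\min(d^{-7/8},d^{-3/2})\,q'^{-11/8}dq'\\
&\le C\min(1,r)^{3/4}q^{-11/8}.
\end{align*}
As $1+y\le Cq/\min(1,r)$, this gives $(1+y)^{3/4}|W|_H\le Cq^{-1/8}$.

Finally, $|\partial_\kappa\log k|$ and $|\partial_\kappa\log r'|$ are at most $1+1/z$. So the $C^{1/4}$ seminorm of $kr'^3h$ in $y$ is at most $Cz^{-1/2}(1+z^{-1/4})q'^{-11/8}$. The same integration bounds the seminorm of $W$ by $Cq^{-7/8}$.
\end{proof}

\section{Some Estimates Outside of a Nontrapping Obstacle}

In this section $\cK\ne\emptyset$. The geometry of $\cK$ is used only through local energy decay. If $v$ solves the homogeneous Dirichlet wave equation with finite energy data supported in $r\le r_0$, then
\begin{equation}\label{LED}
\|\partial v(t)\|_{L^2(r\le r_0)}\le C_{r_0}(1+t)^{-3/2}\|\partial v(0)\|_{L^2}.
\end{equation}
This holds, with a faster rate, for nontrapping obstacles in $\R^4$; see \cite{Me,Ra} and \cite[Section 1]{HMSSZ}.

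For smooth $u$ vanishing for $q\le1$, and $\delta>0$, define
\begin{align*}
\|u\|_{\delta,T}={}&\sup_{t\le T}\,q^{-\delta}(1+y)^{3/4}|W[\beta u]|_H
+\sup_{t\le T,\ r\le2}t^{11/8}\sum_{|\alpha|\le4}|\partial^\alpha u|\\
&+\sup_{t\le T}\sum_{1\le|\alpha|\le401}\|\partial^\alpha u(t)\|_{L^2(\Omega)}.
\end{align*}

\begin{Lemma}\label{bil}
If $\delta+\delta'\le1/20$, then, uniformly in $T$ and $S\in(0,\infty]$,
\[
\|\cG(\chi_Su\tilde u)\|_{\delta+\delta',T}\le C\|u\|_{\delta,T}\|\tilde u\|_{\delta',T}.
\]
Also $\|\cG F\|_{\delta,\infty}\le C\|F\|_{C^{400}}$ for smooth $F$ supported in a fixed compact subset of $\{q\ge1,\ x\in\Omega\}$.
\end{Lemma}
\begin{proof}
Normalize the two norms on the right to be $1$. Let $F=\chi_Su\tilde u$, $v=\cG F$ and $v_0=\Box^{-1}(\beta^2F)$.

Step 1. (Energy) We have $|\beta u|\le Cq^{\delta-1/2}(rt)^{-3/4}$, with $q,r\ge1$ on the support of $\beta u$. With \eqref{L2}, this gives $\|u(t)\|_{L^\infty}\le Ct^{-6/5}$ and $\|u(t)\|_{L^2}\le Ct^{1/20}$, and likewise for $\tilde u$. By the Moser product estimate,
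\[
\|F\|_{H^{400}([t-1,t]\times\Omega)}\le Ct^{-23/20},
\]
which is summable in $t$. The energy inequality for $\partial_t^jv$, $j\le400$, and elliptic regularity bound the third part of the norm of $v$. The same bound holds for $v_0$ in $\R^4$.

Step 2. (Local decay) The profile of $\beta^2F$ satisfies $(1+y)|N|_H\le Cq^{\delta+\delta'}$. By \eqref{wt},
\begin{equation}\label{v0}
(1+y)|W[v_0]|_H\le Cq^{\delta+\delta'}.
\end{equation}
Thus $\|v_0(t)\|_{L^2(r\le3)}\le Ct^{-29/20}$. Interpolation with Step 1 gives $\|v_0(t)\|_{H^1(r\le3)}\le Ct^{-7/5}$. Now
\[
\Box(v-\beta v_0)=(1-\beta^3)F+[\Delta,\beta]v_0
\]
is supported in $r\le2$ and is $O(t^{-7/5})$ in $L^2$. By \eqref{LED}, Duhamel's principle and Poincar\'e's inequality, $\|v(t)\|_{L^2(r\le3)}\le Ct^{-7/5}$. On $[t-1,t]\times\{x\in\Omega:r\le3\}$ we interpolate between $L^2$ and $H^{400}$ and use $H^7\subset C^4$. Since $\frac75(1-\frac7{400})>\frac{11}8$, this bounds the second part of the norm.

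Step 3. (Cutoff) We have $\beta v=v_0+\Box^{-1}h$ with $h=(\beta-\beta^2)F-[\Delta,\beta]v$. By Step 2, Lemma \ref{loc} applies to $h$. Together with \eqref{v0}, it bounds the first part of the norm.

The last assertion follows in the same way, with $v_0=0$ and $h=\beta F-[\Delta,\beta]v$.
\end{proof}

\section{The Limiting Equation on $S^3$}

Equation \eqref{flow} is an ordinary differential equation in $H$. Let $\tau(A_0)$ be the lifespan of the solution $A(s)$ with initial value $A_0$. Then $\tau(cA_0)=\tau(A_0)/c$ for $c>0$, and, where $\tau$ is differentiable,
\begin{equation}\label{dtau}
\tau'(A)\,(KA)^2=-1.
\end{equation}
If $\tau_0=\tau(A_0)<\infty$, put
\[
Z_0(\mu)=(\tau_0-s)A(s),\qquad\mu=\log\frac{\tau_0}{\tau_0-s}.
\]
Then $\tau(Z_0)=1$ and $dZ_0/d\mu=V(Z_0)$, where $V(Z)=(KZ)^2-Z$.

Write $\Lambda(1,\omega)=J_\Lambda(\omega)(1,\omega_\Lambda)$. Then $|\omega-\omega'|^2=J_\Lambda(\omega)J_\Lambda(\omega')|\omega_\Lambda-\omega'_\Lambda|^2$ and $d\omega_\Lambda=J_\Lambda^{-3}d\omega$. Hence the isomorphism $A\mapsto J_\Lambda^{-2}A(\omega_\Lambda)$ of $H$ commutes with $A\mapsto(KA)^2$. In particular $V$ vanishes on
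\[
\mathcal M=\{J_\Lambda^{-2}\}=\big\{(\sqrt{1+|p|^2}+p\cdot\omega)^{-2}:\ p\in\R^4\big\}.
\]
For $B=J_\Lambda^{-2}$, let $|\cdot|_B$ be the Hilbert norm obtained by transporting $|\cdot|_H$ with this isomorphism. Since $K$ has norm $1$ on $H$,
\begin{equation}\label{norm1}
|KB\cdot KA|_B\le|A|_B.
\end{equation}

We use the following theorem of Chen, Li and Ou \cite{CLO} and Li \cite{YL}. Every positive continuous solution of $\tilde w=c\,|\xi|^{-2}*\tilde w^2$ on $\R^3$, with $c>0$, has the form $c_1(c_2+|\xi-\xi_0|^2)^{-1}$. In stereographic coordinates, with $\tilde w=\frac2{1+|\xi|^2}w$, the map $w\mapsto K(w^2)$ becomes $\tilde w\mapsto\frac1{2\pi^2}|\xi|^{-2}*\tilde w^2$. So the theorem says that
\begin{equation}\label{class}
V(Z)=0\text{ and }KZ>0\quad\text{imply}\quad Z\in\mathcal M.
\end{equation}

\subsection{Local Analysis}
\begin{Lemma}\label{local}
Each $B\in\mathcal M$ has a neighborhood $\mathcal N$ on which $\tau$ is finite and of class $C^2$, with the following properties. If $A_0\in\mathcal N$, then $Z_0(\mu)$ converges to a point of $\mathcal M$ at the rate $e^{-\mu/4}$. If $Z,\tilde Z\in\mathcal N$ and $\tau(Z)=\tau(\tilde Z)=1$, then
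\begin{equation}\label{osl}
\langle V(Z)-V(\tilde Z),Z-\tilde Z\rangle_B\le\tfrac14|Z-\tilde Z|_B^2.
\end{equation}
\end{Lemma}
\begin{proof}
By invariance we may take $B=1$. Write $A=e^\nu(1+\psi)$, where $\psi$ has mean zero, and let $m(\psi)=1+O(|\psi|_H^2)$ be the mean of $(1+K\psi)^2$. With $\nu$ as the time variable, \eqref{flow} becomes
\[
\frac{d\psi}{d\nu}=Q(\psi):=\frac{(1+K\psi)^2}{m(\psi)}-1-\psi,\qquad\frac{ds}{d\nu}=\frac{e^{-\nu}}{m(\psi)}.
\]
The operator $Q'(0)=2K-1$ is $0$ in degree one and at most $-1/3$ in higher degrees. Near $0$, the zeros of $Q$ which come from $\mathcal M$ form a smooth graph $\psi_1+\Gamma(\psi_1)$ over the harmonics of degree one, with $\Gamma(\psi_1)=O(|\psi_1|_H^2)$. Write $\psi=\psi_1+\Gamma(\psi_1)+\phi$, where $\phi$ has degrees at least two. Then $Q(\psi)=(2K-1)\phi+O(|\psi|_H|\phi|_H)$. So for small $\psi$,
\[
\frac d{d\nu}|\phi|_H\le-\frac14|\phi|_H,\qquad\Big|\frac{d\psi_1}{d\nu}\Big|_H\le|\phi|_H.
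\]
Hence orbits starting near $0$ stay near $0$, and converge to a point of the graph at the rate $e^{-\nu/4}$.

Along these orbits $Q'(\psi)$ is close to a nonpositive operator. By Gronwall's inequality, the first three derivatives of the flow with respect to its initial value are $O(e^{\nu/2})$. Therefore
\[
\tau(1+\psi(0))=\int_0^\infty\frac{e^{-\nu}d\nu}{m(\psi(\nu))}
\]
is of class $C^2$, and $\tau'(1)A$ is minus the mean of $A$. Since $Z_0=\tau(1+\psi)\cdot(1+\psi)$ and $\mu=\nu+O(1)$, the convergence of $Z_0$ follows.

If $\tau(Z)=\tau(\tilde Z)$, the mean of $Z-\tilde Z$ is $o(1)|Z-\tilde Z|_H$ as $Z,\tilde Z\to1$. As $V'(1)=2K-1$ is nonpositive on functions of mean zero, we obtain \eqref{osl}.
\end{proof}

\subsection{Convergence of Nonnegative Solutions}
\begin{Lemma}\label{global}
Let $A_0\in H$, $A_0\ge0$ and $A_0\ne0$. Then $\tau_0<\infty$, and there is $B\in\mathcal M$ with $|Z_0(\mu)-B|_H\le Ce^{-\mu/4}$. The function $\tau$ is $C^2$ near the compact set $\{Z_0(\mu):\mu\ge0\}\cup\{B\}$.
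\end{Lemma}
\begin{proof}
The function $w=KA$ solves $w'=K(w^2)$, and $w(0)\in H^3\subset C^1$ is positive.

Step 1. (Harnack inequality) For a sphere in $\R^3$ with center $c$ and radius $\lambda$, let $\xi^*$ be the inverse point of $\xi$, and let $\tilde w^*(\xi)=\lambda^2|\xi-c|^{-2}\tilde w(\xi^*)$. Consider the property
\begin{equation}\label{refl}
\tilde w^*\le\tilde w\ \text{ on }|\xi-c|\ge\lambda,\quad\text{for all $|c|\le1$ and all stereographic charts}.
\end{equation}
It holds for $w(0)$ with some $\lambda\in(0,1)$. Indeed, there is $r_1>0$, independent of the chart, of $c$ and of the unit vector $e$, such that $r\tilde w(c+re)$ increases on $[0,r_1]$. This gives \eqref{refl} for $|\xi-c|\le r_1$. For $|\xi-c|\ge r_1$ we have $\tilde w^*\le C\lambda^2|\xi-c|^{-2}\le\tilde w$ if $\lambda$ is small.

Let $G=|\xi|^{-2}*\tilde w^2$. Inverting the part of the integral inside the sphere gives
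\[
(G-G^*)(\xi)=\int_{|\eta-c|\ge\lambda}\Big(\frac1{|\xi-\eta|^2}-\frac{\lambda^2}{|\xi-c|^2|\xi^*-\eta|^2}\Big)\big(\tilde w^2-(\tilde w^*)^2\big)(\eta)\,d\eta,
\]
and the kernel is nonnegative for $|\xi-c|\ge\lambda$. So $w\mapsto K(w^2)$ preserves the closed convex cone of nonnegative continuous functions satisfying \eqref{refl}. By Picard iteration, \eqref{refl} holds for all $s<\tau_0$.

Given $|\xi|\ge1$, choose $c=-a\xi/|\xi|$ with $a>0$ and $a(a+|\xi|)=\lambda^2$. Then $\xi^*=0$, so $\tilde w(\xi)\ge\lambda^2(1+|\xi|)^{-2}\tilde w(0)$. Thus $w(\omega')\ge\frac{\lambda^2}2w(\omega)$ whenever $\omega\cdot\omega'\le0$. Any two points of $S^3$ have a common orthogonal point. Hence $\max w\le4\lambda^{-4}\min w$ for all $s<\tau_0$.

Step 2. (Compactness) Since $|w^2|_H\le C\|w\|_{L^\infty}|A|_H$, the solution continues as long as $w$ is bounded. Comparison with solutions independent of $\omega$ gives $\tau_0<\infty$ and $\min w\le(\tau_0-s)^{-1}\le\max w$. By Step 1, $c\le KZ_0\le C$ with $c>0$. The formula
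\[
Z_0(\mu)=e^{-\mu}Z_0(0)+\int_0^\mu e^{\mu'-\mu}(KZ_0(\mu'))^2d\mu'
\]
now shows successively that $Z_0$ is bounded in $L^2$, $H^1$ and $H^2$, and that the integral is bounded in $H^3$. So the orbit is precompact in $H$. Moreover,
\[
\frac d{d\mu}\int_{S^3}\Big(\frac12Z_0KZ_0-\frac13(KZ_0)^3\Big)=-\int_{S^3}V(Z_0)\,KV(Z_0).
\]
By LaSalle's principle and \eqref{class}, the orbit has a limit point $B\in\mathcal M$. It therefore enters the neighborhood in Lemma \ref{local}, and converges to $B$ at the stated rate. The smooth flow over a finite time transfers the regularity of $\tau$ to the earlier points of the orbit.
\end{proof}

\section{Long Time Behavior of the Profile}

Motivated by Lemma \ref{rep}, we consider the truncated equation
\begin{equation}\label{Vol}
W=\Phi_\e+\cT*(\chi_SW^2),\qquad W=\Phi_\e=0\ \text{ for }s\le0.
\end{equation}
We assume that there are profiles $\Phi_1,\Phi_2,\Phi_3$, independent of $\e$, such that
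\begin{equation}\label{Hyp}
\begin{gathered}
\|\Phi_\e(s)\|\le C\e e^{-s/8},\qquad\|\Phi_j(s)\|\le Ce^{-s/8}\qquad(s\ge0),\\
\Big\|\Phi_\e(s)-\sum_{j=1}^3\e^j\Phi_j(s)\Big\|\le C\e^4\quad(s\le1/\e),\qquad
A_0:=\int_0^\infty\Phi_1(s,0)^2ds\ne0.
\end{gathered}
\end{equation}
Let $\tau_0$ and $B$ be given by Lemma \ref{global}. Put
\[
\mathcal C(A)=2KA\cdot[\bar D(\cE A)^2](0),\qquad b(Z)=\tau'(Z)\,\mathcal C(Z).
\]
By Lemma \ref{const}, $\mathcal C(1)=-2$, and so $b(1)=2$.

\begin{Lemma}\label{main}
There are $\tau_1,\tau_2\in\R$, depending only on the $\Phi_j$, with the following properties. Define
\begin{equation}\label{R}
\log R_\e=\frac{\tau_0}{\e^2}+\frac{\tau_1}\e+b(B)\log\frac1{\e^2}+\tau_2,\qquad S=\log R_\e-L,
\end{equation}
where $L$ is any sufficiently large constant.

{\rm(i)} For small $\e$, equation \eqref{Vol} has a unique global solution, and
\begin{equation}\label{bd}
\|W(s)-\Phi_\e(s)\|\le\frac C{\log R_\e-\min(s,S)},\qquad s\ge0.
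\end{equation}
The constant and the thresholds for $L$ and $\e$ are uniform over all $\Phi_\e$ satisfying \eqref{Hyp} with given $\Phi_j$ and $C$.

{\rm(ii)} As $\e\to0$, $W(s+\log R_\e)$ converges in $X$, locally uniformly in $s\in\R$. The limit $W^B$ depends only on $B$ and $L$, and $|s|W^B(s)\to\cE B$ as $s\to-\infty$.
\end{Lemma}
\begin{proof}
Put $w=W(\cdot,0)$, $A(s)=\int_0^s\chi_Sw^2$ and $a(s)=\sup_{s'\le s}|A(s')|_H$. By Lemma \ref{split}, the equation reads
\begin{equation}\label{Vol2}
W=\Phi_\e+\cE A+D*(\chi_SW^2).
\end{equation}
Its kernel is locally integrable, so there is a unique solution, which continues as long as $\|W\|$ is bounded. By \eqref{D} and a continuity argument, there is $c_0>0$ such that, while $a\le c_0$,
\begin{equation}\label{apr}
\|W\|\le C(\e e^{-s/8}+a),\qquad\|D*(\chi_SW^2)\|\le C(\e^2e^{-s/8}+a^2).
\end{equation}

Step 1. (Initial layer) Let $s_1=100\log(1/\e)$, and define
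\[
W_1=\Phi_1,\qquad W_2=\Phi_2+\cT*W_1^2,\qquad W_3=\Phi_3+2\cT*(W_1W_2).
\]
By Lemma \ref{split}, $W_2=\cE A_0+O(e^{-s/8})$ and $W_3=O(1)$. Since $\int_0^{s_1}\|\cT\|\le Cs_1$, iteration of \eqref{Vol} gives $W=\e W_1+\e^2W_2+\e^3W_3+O(\e^4s_1^3)$ on $[0,s_1]$. Hence $a(s_1)\asymp\e^2$, and
\[
A(s_1)=\e^2A_0+\e^3A_1+\e^4\big(A_2+s_1(KA_0)^2\big)+o(\e^4).
\]
Here, with $w_j=W_j(\cdot,0)$,
\[
A_1=2\int_0^\infty w_1w_2\,ds,\qquad A_2=\int_0^\infty\big(w_2^2-(KA_0)^2+2w_1w_3\big)ds.
\]
By homogeneity, Taylor's formula and \eqref{dtau},
\begin{equation}\label{th1}
\theta_1:=\tau(A(s_1))=\frac{\tau_0}{\e^2}+\frac{\tau_1}\e+c_1-s_1+o(1),\qquad\tau_1=\tau'(A_0)A_1,
\end{equation}
with a constant $c_1$.

Step 2. (Reduction to a differential equation) Let $s_1\le s\le S$ and $a=a(s)\le c_0$. Note that $e^{-s/16}\le\e^6\le Ca^3$. On $[s/2,s]$, \eqref{apr} gives $W=\cE A+O(a^2)$ and $A'=O(a^2)$. Thus
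\[
W(s-\sigma)^2=(\cE A(s))^2+O((1+\sigma)a^3),\qquad0\le\sigma\le s/2.
\]
The integral of $\|D\|$ over $\sigma\ge s/2$ is $O(a^3)$, and so is $\Phi_\e(s)$. Hence $W=\cE A+\bar D(\cE A)^2+O(a^3)$ at $s$. Squaring at $y=0$, we get
\begin{equation}\label{ode}
A'=(KA)^2+\mathcal C(A)+O(a^4).
\end{equation}

Step 3. (Following the flow) For $s\ge s_1$ put
\[
\theta=\tau(A),\qquad Z=\theta A,\qquad\mu=\log(\theta_1/\theta).
\]
Then $\tau(Z)=1$, and $Z=Z_0(0)+O(\e)$ at $\mu=0$. We argue by continuity, as long as $s\le S$, $\theta$ exceeds a large constant $\theta_*$, and $Z$ stays in a small fixed neighborhood of the compact set in Lemma \ref{global}. Then $|A|_H\asymp1/\theta$. By \eqref{ode} and \eqref{dtau}, $\theta$ decreases, $a\asymp1/\theta$, and
\begin{equation}\label{sys}
\frac{d\theta}{ds}=-1+\frac{b(Z)}\theta+O(\theta^{-2}),\qquad
\frac{dZ}{d\mu}=V(Z)+\frac{Y(Z)}\theta+O(\theta^{-2}).
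\end{equation}
Here $b$ and $Y(Z)=\mathcal C(Z)+b(Z)(KZ)^2$ are Lipschitz.

We compare $Z$ with $Z_0$. On a fixed initial interval of $\mu$ we use that $V$ is Lipschitz, and afterwards we use \eqref{osl}. Since $1/\theta=e^\mu/\theta_1$ and $e^\mu\le C\e^{-2}$, Gronwall's inequality gives
\begin{equation}\label{ZZ0}
|Z-Z_0(\mu)|_H\le C(\e e^{\mu/4}+\theta^{-1})\le C(\e^{1/2}+\theta^{-1}).
\end{equation}
Thus $Z$ does not leave the neighborhood if $\theta_*$ is large.

By \eqref{sys}, $\frac d{d\mu}(s+\theta)=b(Z)+O(1/\theta)$. Define
\[
\tau_2=c_1+b(B)\log\tau_0+\int_0^\infty\big(b(Z_0(\mu))-b(B)\big)d\mu.
\]
Integrating and using \eqref{th1}, \eqref{ZZ0} and Lemma \ref{global}, we obtain
\begin{equation}\label{clock}
s+\theta+b(B)\log\theta=\log R_\e+O\big(\theta^{-1}+(\e^2\theta)^{1/4}\big)+o(1).
\end{equation}
If $L$ is large, it follows that $\theta$ does not reach $\theta_*$ for $s\le S$, and that $\theta\asymp\log R_\e-s$ on $[s_1,S]$. In particular $a(S)\le C/L$. By \eqref{apr}, $a(S+1)\le2a(S)$, and $A$ is constant afterwards. Now \eqref{Vol2} and \eqref{apr} give (i).

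Step 4. (Two solutions are close in the remote past) Let $W$ and $\tilde W$ be two solutions with the same $B$ and $L$. Their parameters $\e,\tilde\e$ and their profiles $\Phi_j$ may differ. Translate each of them in $s$ by its own $\log R_\e$, so that $S=-L$. Below, $o(1)$ refers to $\e,\tilde\e\to0$ with $s$ and $\theta$ bounded.

Regard $Z$ and $\tilde Z$ as functions of $\theta$. By \eqref{ZZ0}, both equal $B+O(1/\theta)+o(1)$. By \eqref{sys}, both satisfy
\[
-\theta\frac{dZ}{d\theta}=V(Z)+\frac{Y(B)}\theta+O(\theta^{-2})+o(1).
\]
Applying \eqref{osl} from $\theta^3$ down to $\theta$, we get $|Z-\tilde Z|_H\le C\theta^{-2}+o(1)$ at equal values of $\theta$. At equal values of $s$, \eqref{clock} gives $|\theta-\tilde\theta|\le C/|s|+o(1)$. Since $A=Z/\theta$ and $dA/d\theta=O(\theta^{-2})$, we conclude that
\begin{equation}\label{close}
|A(s)-\tilde A(s)|_H\le C|s|^{-3}+o(1),\qquad s\le-L.
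\end{equation}

Step 5. (Convergence) Fix $L'>L$. For $s\ge-2L'$ put
\[
n(s)=\sup_{[-2L',s]}|A-\tilde A|_B,\qquad
m(s)=n(s)+e^{-(s+2L')/8}+\sup_{[-2L',\infty)}\|\Phi_\e-\tilde\Phi_{\tilde\e}\|.
\]
The last term is $o(1)$. We subtract the two equations \eqref{Vol2}. Everywhere $\|W\|+\|\tilde W\|\le C/L\le1$. Moreover, $m(s-\sigma)\le e^{\sigma/8}m(s)$ if $s-\sigma\ge-2L'$, and $1\le e^{\sigma/8}m(s)$ otherwise. By \eqref{D}, the convolution term can be absorbed, and we get
\[
\|W-\tilde W\|\le Cm,\qquad w-\tilde w=K(A-\tilde A)+O(m/L)+o(1).
\]
On $[-L',-L]$, \eqref{ZZ0} and \eqref{clock} give
\[
w+\tilde w=\frac2{|s|}\Big(KB+O\Big(\frac{\log L}L\Big)+o(1)\Big).
\]
Since $(A-\tilde A)'=(w+\tilde w)(w-\tilde w)$, it follows from \eqref{norm1}, for large $L$, that
\[
n'\le\frac5{2|s|}\big(n+e^{-L'/8}+o(1)\big)\quad\text{a.e. on }[-L',-L].
\]
On $[-L,-L+1]$ we have $n'\le Cm$, and afterwards $n$ is constant. By \eqref{close}, $n(-L')\le CL'^{-3}+o(1)$. Therefore
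\[
\sup_{s\ge-L'}\|W-\tilde W\|\le CL'^{5/2}\big(L'^{-3}+e^{-L'/8}\big)+o(1).
\]
Let first $\e,\tilde\e\to0$ and then $L'\to\infty$. This shows that the translated solutions converge, and that the limit depends only on $B$ and $L$. Its behavior at $-\infty$ follows from \eqref{apr}, \eqref{ZZ0} and \eqref{clock}.
\end{proof}

\section{Blow-up Profile and Lifespan of Solutions to Problem \eqref{P}}

We now prove Theorems \ref{T1} and \ref{T2}. For a short fixed time the solution is smooth in $(\e,t,x)$ and is supported away from $\cK$. Multiply it by a smooth function of $t$ which passes from $0$ to $1$ during this time, and translate $t$ by a constant. Neither operation affects the theorems. The problem becomes
\begin{equation}\label{P2}
\Box u=u^2+F_\e,\qquad u|_{\partial\cK}=0,\qquad u=0\ \text{ for }q\le1.
\end{equation}
Here $F_\e=\e F_1+\e^2F_2+\e^3F_3+O(\e^4)$ in $C^\infty$, with support in a fixed compact subset of $\{q\ge1,\ x\in\Omega\}$.

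\subsection{The Truncated Problem}
Let $u^\sharp$ solve \eqref{P2} with $u^2$ replaced by $\chi_Su^2$. Then
\begin{equation}\label{h}
\Box(\beta u^\sharp)=\chi_S(\beta u^\sharp)^2+h,\qquad
h=\beta F_\e+\chi_S(\beta-\beta^2)(u^\sharp)^2-[\Delta,\beta]u^\sharp.
\end{equation}
So $W[\beta u^\sharp]$ solves \eqref{Vol} with $\Phi_\e=W[\Box^{-1}h]$. Put
\[
u^{(1)}=\cG F_1,\qquad u^{(2)}=\cG\big(F_2+\chi_S(u^{(1)})^2\big),\qquad u^{(3)}=\cG\big(F_3+2\chi_Su^{(1)}u^{(2)}\big).
\]
Let $h_j$ be the coeffic, $j\le3$, of $\e^j$ when $\sum\e^ju^{(j)}$ is substituted for $u^\sharp$ in $h$. If $\cK=\emptyset$, then simply $h=F_\e$ and $h_j=F_j$. By Lemmas \ref{bil} and \ref{loc}, $\|W[\Box^{-1}h_j](s)\|\le Ce^{-s/8}$ uniformly in $S$. These profiles do not depend on $S$ for $s\le S$. We denote them by $\Phi_j$ when $S=\infty$.

We have $\Phi_1=W[\beta u^{(1)}]$, so $A_0=\frac12\int\mathcal F^2dq$. If $A_0$ were zero, \eqref{L2} and local decay would give $\|u^{(1)}(t)\|_{L^2}\to0$. The second derivatives of $u^{(1)}$ are bounded in $L^2$, so by interpolation on unit time slabs its conserved energy would vanish. This contradicts $(f,g)\ne0$. Hence $A_0\neq0$, and we define $R_\e$ and $S$ by \eqref{R}.

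\begin{Lemma}\label{trunc}
For small $\e$, the solution $u^\sharp$ is global and $\Phi_\e$ satisfies \eqref{Hyp}. Moreover $|h|+|(1-\beta)u^\sharp|\le C\e t^{-11/8}$.
\end{Lemma}
\begin{proof}
If $\cK=\emptyset$, we define $u^\sharp$ by Lemma \ref{main}, and there is nothing more to prove. Otherwise $\chi_S$ is smooth in $\overline\Omega$, and $u^\sharp$ is a smooth local solution. Let $\delta=1/80$ and $M=\|u^{(1)}\|_{\delta,\infty}$. Assume that
\begin{equation}\label{boot}
\|u^\sharp\|_{\delta,T}\le(M+1)\e.
\end{equation}
Put $e_m=u^\sharp-\sum_{j<m}\e^ju^{(j)}$. The quadratic source terms in the equations for $e_2,e_3,e_4$ are $\chi_S$ times
\[
(u^\sharp)^2,\qquad e_2(u^\sharp+\e u^{(1)}),\qquad2\e u^{(1)}e_3+e_2^2,
\]
respectively. Lemma \ref{bil} therefore gives $\|e_m\|_{m\delta,T}\le C\e^m$ for $m\le4$. Consequently $h^\flat=h-\sum\e^jh_j$ is $O(\e^4t^{-11/8})$ in $C^3$ for $t\le T$. Extend it to $t>T$ as $(T/t)^{11/8}h^\flat(T,x)$. By Lemma \ref{loc}, the resulting $\Phi_\e$ satisfies \eqref{Hyp} uniformly in $T$ and $L$, and $\Phi_\e=\e\Phi_1+O(\e^2)$.

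The solution $W$ given by Lemma \ref{main} equals $W[\beta u^\sharp]$ for $t\le T$, by \eqref{wt} and Gronwall's inequality. The right side of \eqref{bd} is $O(\e^2)$ for $s\le1/\e$, and is always bounded. Hence
\[
e^{-\delta s}\|W(s)-\e\Phi_1(s)\|\le C\e^2.
\]
The other two parts of the norm do not involve $\delta$, and are controlled by the bound on $e_2$. Thus $\|u^\sharp\|_{\delta,T}\le M\e+C\e^2$. This improves \eqref{boot}, and the lemma follows by continuity.
\end{proof}

Write $R=R_\e$, $\phi_\e=(u^\sharp)_R$ and $q_0=e^{-L}$. Let $\phi$ be the function supported in the forward cone whose profile is $W^B$. By \eqref{bd},
\[
\int_{-\infty}^{-L'}\|W(s+\log R)\|^2ds\le C(\e^2+1/L'),\qquad L'\ge L.
\]
Hence \eqref{L2} and Lemmas \ref{main} and \ref{trunc} give, for every $T<\infty$,
\begin{equation}\label{cL2}
\phi_\e\to\phi\quad\text{in }C((-\infty,T];L^2).
\end{equation}
The rescaled source $R^4h(Rt,Rx)$ has $L^1$ norm $O(1/R)$. So $\Box\phi=\chi_{-L}\phi^2$ in $\R^{1+4}$.

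Let $\psi_\e$ and $\psi$ be the products of $\phi_\e$ and $\phi$ with the indicator function of $\{q\ge q_0\}$. On $\{q\ge q_0,\ t\le T\}$, a function with profile $W$ is bounded by $Cr^{-3/4}\|W\|$. The rescaling of $(1-\beta)u^\sharp$ has $L^4_x$ norm $O(R^{-3/8})$ there. Therefore
\begin{equation}\label{cL4}
\psi_\e\to\psi\quad\text{in }L^\infty([0,T];L^4).
\end{equation}

\subsection{Removal of the Truncation}
We shall use the following uniqueness statement.

\medskip
\noindent(U) \emph{Two solutions of $\Box u=u^2+F$ on an open subset of $\R^{1+4}$ which contains the backward light cone of each of its points coincide, provided that they agree on $\{q<c\}$ for some $c>0$ and belong to $L^4_{loc}$ on $\{q>0\}$.}
\medskip

\noindent Indeed, their difference satisfies $\Box z=Gz$ with $z\in L^{10/3}_{loc}$ and $G\in L^{5/2}_{loc}$. It vanishes by the Strichartz estimate $\|\Box^{-1}F\|_{L^{10/3}}\le C\|F\|_{L^{10/7}}$ of \cite{St}, applied on successive short time slices of a backward cone.

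Write $u_R=\phi_\e+v_\e$. Then $v_\e$ is supported in $q\ge q_0$. It solves the Dirichlet problem in $R^{-1}\Omega$, with zero data, for
\begin{equation}\label{v}
\Box v_\e=v_\e^2+G_\e,\qquad G_\e=2\psi_\e v_\e+(1-\chi_{-L})\psi_\e^2.
\end{equation}
Since $\dot H^1\subset L^4$, this problem is locally well posed in the energy space, uniformly in $\e$. Its lifespan is $T_\e/R$. Indeed, $v_\e$ has bounded energy exactly as long as $u$ is bounded in $L^4$. In that case $u$ stays smooth, by the energy estimates for $\partial_t^ju$, the inclusion $H^1\cdot H^1\subset L^2$ and elliptic regularity.

Let $v$ solve \eqref{v} in $\R^4$ with $\psi$ in place of $\psi_\e$, and let $T^B$ be its lifespan. Then $U^B=\phi+v$ is a nonzero solution of $\Box U^B=(U^B)^2$ for $t<T^B$.

\begin{Lemma}\label{final}
We have $T^B<\infty$ and $T_\e/R_\e\to T^B$. For $T<T^B$, $u_{R_\e}\to U^B$ in $C((-\infty,T];L^2)$. Moreover $U^B\notin L^4(\{q\ge q_0,\ t<T^B\})$.
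\end{Lemma}
\begin{proof}
Step 1. (The limit blows up) Suppose that $T^B=\infty$. Translate $U^B$ in time so that it is supported in $r\le t-1$. The function $\Psi=1/(t+\rho)$ satisfies $\Box\Psi=0$ and $\Psi_t=-\Psi/\rho$ for $r<t$. For $\lambda\ge2$ put
\[
\eta=(1-t/\lambda)_+^4,\qquad I(\lambda)=\iint(U^B)^2\Psi\eta=\iint U^B\,\Box(\Psi\eta).
\]
We have $\lambda\partial_\lambda\eta=4(t/\lambda)(1-t/\lambda)_+^3$. By the Cauchy--Schwarz inequality,
\[
I^2\le C\lambda I'\iint_{r+1\le t\le\lambda}\frac\lambda t\Big(\frac\Psi{\lambda^4}+\frac\Psi{\lambda^2\rho^2}\Big)dxdt\le C\lambda I'\log\lambda.
\]
Thus $(1/I)'\le-c/(\lambda\log\lambda)$ for large $\lambda$. This is impossible, since $1/I>0$. Hence $T^B<\infty$.

The energy inequality gives $\|\partial v(t)\|_2\le C\int_0^t(1+\|v\|_4^2)$. Consequently
\begin{equation}\label{div}
\int_0^{T^B}\|v\|_4^2\,dt=\int_0^{T^B}\|\partial v\|_2^2\,dt=\infty,
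\end{equation}
which proves the last assertion of the lemma.

Step 2. (Lower bound) The function $\zeta_R=\chi(-1-2\log r/\log R)$ vanishes for $r\le1/R$, and $1-\zeta_R\to0$ in $H^2(\R^4)$. Let $F$ be smooth and compactly supported, and let $z=\Box^{-1}F$. Then $\zeta_Rz$ satisfies the boundary condition. On bounded time intervals, $\Box(\zeta_Rz)\to F$ in $L^1L^2$ and $\zeta_Rz\to z$ in energy. By the energy inequality and density, for every $F\in L^1L^2$ the Dirichlet solutions in $R^{-1}\Omega$ converge in energy to $\Box^{-1}F$.

Apply this to $F=\Box v$ on $[0,T]$, where $T<T^B$. By \eqref{cL4} and Gronwall's inequality, $v_\e$ exists on $[0,T]$ for small $\e$, and converges to $v$ in energy, hence also in $C_tL^2$. With \eqref{cL2}, this proves the convergence of $u_R$ and the inequality $\liminf T_\e/R\ge T^B$.

Step 3. (Upper bound) Suppose that $v_\e$ exists on $[0,T_1]$ for a fixed $T_1>T^B$ and a sequence $\e\to0$. Put
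\[
M=\|v_\e\|_2^2,\qquad Y=\int_0^t\|\partial v_\e\|_2^2,\qquad E=\frac12\|\partial v_\e\|_2^2-\frac13\int v_\e^3.
\]
By \eqref{cL4}, $\|G_\e\|_2\le C(1+\|\nabla v_\e\|_2)$. Since $E'=\int G_\e\partial_tv_\e$, we have $M+|E|\le C(1+Y)$. Hence
\begin{align*}
M''&=5\|\partial_tv_\e\|_2^2+\|\nabla v_\e\|_2^2-6E+2\int v_\e G_\e\\
&\ge5\|\partial_tv_\e\|_2^2+\tfrac12\|\nabla v_\e\|_2^2-C_1(1+Y).
\end{align*}
Let $J=1+M+C_1\int_0^t(t-t')(1+Y(t'))dt'$. Then $J'(0)=0$ and $J''\ge5\|\partial_tv_\e\|_2^2+\frac12\|\nabla v_\e\|_2^2$. It follows that $Y\le2J'$, and then that $J'\le2\sqrt J\,\|\partial_tv_\e\|_2+CJ$. Therefore $JJ''\ge\frac98(J')^2-CJ^2$, that is,
\[
p'\ge\tfrac18p^2-C,\qquad p=J'/J\ge0.
\]
As $p$ stays finite on $[0,T_1]$, it is bounded on $[0,T^B]$ uniformly in $\e$. So are $J$, $J'$ and $Y$. By Step 2, this contradicts \eqref{div}.
\end{proof}

\subsection{Identification of the Limit}
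It remains to show that $b(B)=2$ for all $B\in\mathcal M$, and that the solutions $U^B$ are transforms of a single one.

Fix $\Lambda$, and let $B=J_\Lambda^{-2}$. Take $\cK=\emptyset$ and a radial $F\in C_c^\infty$ such that $\Box^{-1}F$ has a nonzero radiation field $\mathcal F(q)$. After a time translation, both $F$ and $F\circ\Lambda$ are supported in $q\ge1$. Sections 7.1 and 7.2 apply to \eqref{P2} with $F_\e=\e F$, and also with $F_\e=\e F\circ\Lambda$.

In the first problem $A_0$ is a positive constant $c$, so the limit in Lemma \ref{global} is $1$. In the second, note that as $r\to\infty$ at fixed $q$, the map $\Lambda$ multiplies $r$ by $J_\Lambda$ and $q$ by $J_\Lambda^{-1}$. So the radiation field is $J_\Lambda^{-3/2}\mathcal F(q/J_\Lambda)$, we have $A_0=cB$, and the limit is $B$. For these problems the truncated solution is independent of $S$ on $\{s\le S\}$. By (U) and the last assertion of Lemma \ref{final}, $U^B$ and $T^B$ are therefore independent of $L$.

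Let $u^\sharp,\tilde u^\sharp$ be the two truncated solutions, and let $R_\e,\tilde R_\e$ be the two scales \eqref{R}. In the forward cone $q\circ\Lambda\asymp q$. So (U) gives
\begin{equation}\label{cov}
\tilde u^\sharp=u^\sharp\circ\Lambda\quad\text{on }\{q<c'\min(R_\e,\tilde R_\e)\}
\end{equation}
for some $c'>0$. Suppose that $\tilde R_\e/R_\e$ tends to $0$ or $\infty$ along a sequence, and rescale \eqref{cov} by the smaller scale. One side tends to zero almost everywhere, by \eqref{bd}. The other has a nonzero limit, by Lemma \ref{main}(ii). This contradiction shows that $\log(\tilde R_\e/R_\e)$ is bounded. In view of the form of \eqref{R}, the ratio is a constant $m_\Lambda>0$, and
\[
b(B)=b(1)=2.
\]
Now \eqref{R} and Lemma \ref{final} give \eqref{life}, with $C_0=e^{\tau_2}T^B$. Theorem \ref{T2} is proved.

Passing to the limit in \eqref{cov}, we get $U^B=(U^1\circ\Lambda)_{m_\Lambda}$ for small $q$. Set $T_*(\Lambda)=m_\Lambda T^B$, and define $U$ on $\Lambda(\{t<T_*(\Lambda)\})$ by
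\[
U\circ\Lambda=(U^B)_{1/m_\Lambda}.
\]
All these definitions agree with $U^1$ for small $q$. By (U), they agree on their overlaps. The function $U^1$ is radial, as a limit of radial solutions. By (U) and the blow-up property in Lemma \ref{final}, both $\mathcal D$ and $U$ are invariant under rotations. The limit \eqref{vertex} follows from Lemma \ref{main}(ii) and \eqref{E}. The other assertions of Theorem \ref{T1}(i) follow from \eqref{cL2}, \eqref{cL4} and Lemma \ref{final}.

Finally, for given $\cK,f,g$, choose $\Lambda$ so that $J_\Lambda^{-2}$ is the limit in Lemma \ref{global}. Then $\lambda_\e/R_\e\to1/m_\Lambda$, and Lemma \ref{final} gives \eqref{conv}. This completes the proof of Theorem \ref{T1}.\qed

\begin{thebibliography}{99}\small
\bibitem{BKL} J. Bricmont, A. Kupiainen and G. Lin, Renormalization group and asymptotics of solutions of nonlinear parabolic equations, Comm. Pure Appl. Math. 47 (1994).
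\bibitem{CT} J. Cheeger and M. Taylor, On the diffraction of waves by conical singularities I, Comm. Pure Appl. Math. 35 (1982).
\bibitem{CLO} W. Chen, C. Li and B. Ou, Classification of solutions for an integral equation, Comm. Pure Appl. Math. 59 (2006).
\bibitem{DMSZ} Y. Du, J. Metcalfe, C. D. Sogge and Y. Zhou, Concerning the Strauss conjecture and almost global existence for nonlinear Dirichlet-wave equations in 4-dimensions, Comm. Partial Differential Equations 33 (2008).
\bibitem{HMSSZ} K. Hidano, J. Metcalfe, H. F. Smith, C. D. Sogge and Y. Zhou, On abstract Strichartz estimates and the Strauss conjecture for nontrapping obstacles, Trans. Amer. Math. Soc. 362 (2010).
\bibitem{Ho} L. H\"ormander, On the fully nonlinear Cauchy problem with small data II, in: Microlocal Analysis and Nonlinear Waves, Springer, 1991.
\bibitem{ISW} M. Ikeda, M. Sobajima and K. Wakasa, Blow-up phenomena of semilinear wave equations and their weakly coupled systems, J. Differential Equations 267 (2019).
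\bibitem{JX} T. Jin and J. Xiong, A fractional Yamabe flow and some applications, J. Reine Angew. Math. 696 (2014).
\bibitem{Le} H. A. Levine, Instability and nonexistence of global solutions to nonlinear wave equations of the form $Pu_{tt}=-Au+\mathcal F(u)$, Trans. Amer. Math. Soc. 192 (1974).
\bibitem{LZ} T.-T. Li and Y. Zhou, A note on the life-span of classical solutions to nonlinear wave equations in four space dimensions, Indiana Univ. Math. J. 44 (1995).
\bibitem{YL} Y. Y. Li, Remark on some conformally invariant integral equations: the method of moving spheres, J. Eur. Math. Soc. 6 (2004).
\bibitem{Li} H. Lindblad, Blow-up for solutions of $\Box u=|u|^p$ with small initial data, Comm. Partial Differential Equations 15 (1990).
\bibitem{LS} H. Lindblad and C. D. Sogge, Long-time existence for small amplitude semilinear wave equations, Amer. J. Math. 118 (1996).
\bibitem{Me} R. B. Melrose, Singularities and energy decay in acoustical scattering, Duke Math. J. 46 (1979).
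\bibitem{Ra} J. Ralston, Note on the decay of acoustic waves, Duke Math. J. 46 (1979).
\bibitem{SW} M. Sobajima and K. Wakasa, Finite time blowup of solutions to semilinear wave equation in an exterior domain, arXiv:1812.09182.
\bibitem{St} R. S. Strichartz, Restrictions of Fourier transforms to quadratic surfaces and decay of solutions of wave equations, Duke Math. J. 44 (1977).
\bibitem{TW} H. Takamura and K. Wakasa, The sharp upper bound of the lifespan of solutions to critical semilinear wave equations in high dimensions, J. Differential Equations 251 (2011).
\bibitem{Wa} C. Wang, Long time existence for semilinear wave equations on asymptotically flat space-times, arXiv:1504.05652.
\bibitem{Ye} R. Ye, Global existence and convergence of Yamabe flow, J. Differential Geom. 39 (1994).
\bibitem{YZ} B. Yordanov and Q. S. Zhang, Finite time blow up for critical wave equations in high dimensions, J. Funct. Anal. 231 (2006).
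\bibitem{ZZ} D. Zha and Y. Zhou, Lifespan of classical solutions to quasilinear wave equations outside of a star-shaped obstacle in four space dimensions, arXiv:1503.02113.
\bibitem{Zh} Y. Zhou, Blow up of solutions to semilinear wave equations with critical exponent in high dimensions, Chinese Ann. Math. Ser. B 28 (2007).
\bibitem{ZH} Y. Zhou and W. Han, Life-span of solutions to critical semilinear wave equations, Comm. Partial Differential Equations 39 (2014).
\end{thebibliography}
\end{document}
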